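\documentclass[a4paper,11pt]{article}
\usepackage{geometry}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\e}{\varepsilon}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\ini}{\mathrm{in}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cT}{\mathcal T}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\PP}{\mathbb P}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dv}{div}

\begin{document}
\title{The Semi-Classical Limit from the Dirac--Maxwell System to the Relativistic Vlasov--Maxwell System}
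\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that mixed-state solutions of the three-dimensional Dirac--Maxwell system converge, as $\hbar\to0$, to solutions of the two-species relativistic Vlasov--Maxwell system with spin transport. The field is self-consistent, the charges are not smeared, and the speed of light and the coupling constant are fixed. The data may be large. The initial state is subject to a Pauli-type operator bound and a bound on its momentum moments; its Wigner transform need be neither smooth nor polarized. The solutions exist on a time interval independent of $\hbar$, and the limit holds for as long as the Vlasov--Maxwell system has a regular solution. The main tool is an exact identity for the gauge-invariant Wigner matrix, by which the field gains one derivative uniformly in $\hbar$. This extends the result of Golse, Leopold, Mauser, M\"oller and Saffirio from external to self-consistent fields. For external fields we obtain their limit equations assuming only square integrable $E$ and $B$.
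\end{abstract}

\section{Introduction}

The Dirac--Maxwell system describes relativistic charges of spin $\frac12$ moving in the electromagnetic field that they generate. We set the mass, the charge and the speed of light equal to one and write $\hbar=\e\in(0,1]$. The Dirac Hamilton operator on $\mathfrak H=L^2(\R^3,\mathbb C^4)$ is then
\begin{equation}\label{eq:H}
H=\alpha\cdot(-i\e\nabla-A)+\beta-A_0 ,
\end{equation}
where $\alpha_1,\alpha_2,\alpha_3,\beta$ are the Dirac matrices: they are Hermitian, anticommute, and have square $I_4$. We study the limit $\e\to0$ when $(A_0,A)$ is determined by Maxwell's equations.

For \emph{external} potentials this limit is well understood. G\'erard, Markowich, Mauser and Poupaud \cite{GMMP} treated smooth static potentials by means of Wigner matrices, and Spohn \cite{Spohn} derived the precession of the spin. Golse, Leopold, Mauser, M\"oller and Saffirio \cite{GLMMS} allowed time-dependent potentials $A\in C^1_tH^s_x$, $s>5/2$, and $A_0\in C^1_tH^1_x$, for mixed states with Wigner transform bounded in $L^2$. Golse and M\"oller \cite{GM1} recently obtained a convergence rate for more regular external potentials and data.

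The derivation of the Vlasov--Maxwell system with a \emph{self-consistent} field is stated as an open problem in \cite{GLMMS}. Two obstacles are identified there: one needs strong convergence of the fields, and the Dirac energy has no sign. The available results with a Maxwell coupling concern other regimes. Mauser and Selberg \cite{MS} let the speed of light tend to infinity as well, and reach the Vlasov--Poisson system. Sparber and Markowich \cite{SM} justify a WKB expansion in a weakly nonlinear scaling. Leopold and Saffirio \cite{LS} derive a regularized Vlasov--Maxwell system from the Maxwell--Schr\"odinger equations for extended charges. Salvi \cite{Salvi} and Ben Porat \cite{BP} treat monokinetic data for the Klein--Gordon and Schr\"odinger couplings, and arrive at Euler--Maxwell systems. In the electrostatic case the limit for mixed states goes back to \cite{LP,MM}.

In this paper we derive the Vlasov--Maxwell system from the Dirac--Maxwell system, without regularization and without smallness. To our knowledge this is the first such derivation. Informally, our result reads as follows.

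\begin{theorem*}
Let the initial density operators be bounded by $C\e^3$ and have enough momentum moments, uniformly in $\e$, and let the initial fields be sufficiently regular. Then the Dirac--Maxwell system has a solution on a time interval independent of $\e$. Along subsequences, the fields converge strongly and the Wigner matrices weakly to a solution of the relativistic Vlasov--Maxwell system with spin. If the Vlasov--Maxwell system has a regular solution on $[0,T]$, then the whole family converges on $[0,T]$.
\end{theorem*}

\subsection{The relativistic Vlasov--Maxwell system}

For $v\in\R^3$ put
\[
\jb v=\sqrt{1+|v|^2},\qquad \hat v=\frac v{\jb v},\qquad h(v)=\alpha\cdot v+\beta,\qquad
\Pi_\pm(v)=\frac12\Big(I_4\pm\frac{h(v)}{\jb v}\Big).
\]
Since $h(v)^2=\jb v^2$, the $\Pi_\pm$ are the spectral projections of $h$. With the Lorentz forces $F^{\mathrm L}_\pm=E\pm\hat v\times B$, the limit system is
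\begin{equation}\label{eq:VM}
\begin{gathered}
\partial_tf_\pm\pm\hat v\cdot\nabla_xf_\pm+F^{\mathrm L}_\pm\cdot\nabla_vf_\pm=0,\\
\partial_tE=\nabla\times B-J,\qquad \partial_tB=-\nabla\times E,\qquad \dv E=\rho,\qquad\dv B=0,\\
\rho=\int(f_++f_-)\,dv,\qquad J=\int\hat v\,(f_+-f_-)\,dv .
\end{gathered}
\end{equation}
The spin is carried by Hermitian matrices $W_\pm=\Pi_\pm W_\pm\Pi_\pm$ with $f_\pm=\tr W_\pm$, which solve
\begin{gather}
\partial_tW_\pm\pm\hat v\cdot\nabla_xW_\pm+F^{\mathrm L}_\pm\cdot\nabla_vW_\pm=[\Omega_\pm,W_\pm],\label{eq:spin}\\
\Omega_\pm=[F^{\mathrm L}_\pm\cdot\nabla_v\Pi_\pm,\Pi_\pm]\pm\jb v\,B\cdot(\nabla_v\Pi_\pm\times\nabla_v\Pi_\pm).\notag
\end{gather}
The two summands of $\Omega_\pm$ correspond to the Berry term and the Poissonian curvature of \cite{Spohn,GLMMS}. The trace of \eqref{eq:spin} is the first line of \eqref{eq:VM}.

\subsection{The Dirac--Maxwell system for density operators}

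The state is a self-adjoint trace-class operator $R$ on $\mathfrak H$, whose kernel we also denote by $R$. In Coulomb gauge, $\dv A=0$, the system reads
\begin{equation}\label{eq:DM}
\begin{gathered}
i\e\partial_tR=[H,R],\qquad \Delta A_0=\rho,\qquad(\partial_t^2-\Delta)A=\PP J,\\
\rho(t,x)=\tr R(t,x,x),\qquad J(t,x)=\tr\big(\alpha R(t,x,x)\big),
\end{gathered}
\end{equation}
where $\PP$ is the Leray projection and $A_0=\Delta^{-1}\rho$ vanishes at infinity. The initial values of $(R,A,\partial_tA)$ are $(R_\ini,A_\ini,\dot A_\ini)$. The fields $E=\nabla A_0-\partial_tA$ and $B=\nabla\times A$ satisfy the second line of \eqref{eq:VM}.

\subsection{The gauge-invariant Dirac--Wigner equation}

We use the gauge-invariant Wigner transform of Stratonovich \cite{Strat}. It was applied to the Dirac equation in \cite{VGE}, and to velocity averaging for Schr\"odinger operators in \cite{GM2}. For a function $g$ on $\R^3$ let
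\[
\bar g(x,y)=\int_{-1/2}^{1/2}g(x+s\e y)\,ds,\qquad
\bar g_{1,2}(x,y)=\int_{-1/2}^{1/2}\big(\tfrac12\pm s\big)\,g(x+s\e y)\,ds ,
\]
with the upper sign for $\bar g_1$. Define
\begin{equation}\label{eq:K}
K^\e(t,x,y)=e^{-iy\cdot\bar A}\,R\big(t,x+\tfrac{\e y}2,x-\tfrac{\e y}2\big),\qquad
W^\e(t,x,v)=\frac1{(2\pi)^3}\int K^\e e^{-iv\cdot y}\,dy .
\end{equation}
The ordinary Wigner transform is obtained by omitting the phase. Both have $L^2$ norm $(2\pi\e)^{-3/2}\|R\|_{\mathfrak S^2}$, where $\mathfrak S^2$ is the Hilbert--Schmidt class. In Appendix \ref{app:A} we derive
\begin{equation}\label{eq:DW}
\partial_tK^\e+\frac i\e\cL K^\e=\cN^\e,\qquad
\cN^\e=iy\cdot\big(\bar E\,K^\e+(\alpha\times\bar B_1)K^\e+K^\e(\alpha\times\bar B_2)\big).
\end{equation}
Here $\cL$ has constant coefficients. In the variables $(k,v)$ dual to $(x,y)$ it is
\begin{equation}\label{eq:L}
\cL Z=h(v')Z-Zh(v''),\qquad v'=v+\tfrac{\e k}2,\quad v''=v-\tfrac{\e k}2 .
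\end{equation}
The singular term in \eqref{eq:DW} does not contain the field, and the field terms carry no negative power of $\e$.

\subsection{Analogy with nonresonant smoothing}

Classical particles are slower than light, so $\hat v\cdot k\neq\pm|k|$ for $k\ne0$. Dividing by $|k|\pm\hat v\cdot k$ makes the Vlasov--Maxwell field one derivative smoother than the energy estimate predicts. This mechanism is due to Glassey and Strauss \cite{GS}. It was developed in \cite{KS} and, as nonresonant smoothing, by Bouchut, Golse and Pallard \cite{BGP}.

The frequencies of \eqref{eq:DW} are $\e^{-1}(\pm\jb{v'}\pm\jb{v''})$, with independent signs. They too never equal $\pm|k|$: a free massive particle cannot emit a photon, and a single photon cannot create a pair. Lemma \ref{lem:normal} turns this into an exact formula, with denominator $|k|(1+|v\times k|^2/|k|^2)$ independent of $\e$. The formula is a normal form in the sense of Shatah \cite{Shatah}. It gives the compactness of the fields, and the energy is never used.

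We combine it with the propagation of moments. That technique comes from Lions and Perthame \cite{LPe}; see \cite{Laf} for the Hartree equation, and \cite{LuS} for its use with Strichartz estimates in the Vlasov--Maxwell system.

\section{Main results}

Throughout, $N=100$ and $D=(1-\e^2\Delta)^{1/2}$. We have not tried to optimize $N$. We make the following assumptions, with $C_0$ independent of $\e$.
\begin{enumerate}[(H1)]
\item $R_\ini^\e$ is self-adjoint, and there is an operator $\Gamma^\e_\ini$ with
\[
-\Gamma_\ini^\e\le R_\ini^\e\le\Gamma_\ini^\e,\qquad \Gamma_\ini^\e\le C_0\e^3,\qquad \Tr(D^N\Gamma_\ini^\e D^N)\le C_0 .
\]
(For a density operator one takes $\Gamma^\e_\ini=R^\e_\ini$.)
\item $A_\ini^\e$, $\dot A_\ini^\e$ are real and divergence free, and $\|D^NA^\e_\ini\|_{H^2}+\|D^N\dot A^\e_\ini\|_{H^1}\le C_0$.
\item As $\e\to0$, $(A_\ini^\e,\dot A_\ini^\e)\to(A_\ini,\dot A_\ini)$ in $H^1\times L^2$ and $W^\e(0)\rightharpoonup W_\ini$ in $L^2(\R^6)$. The densities $\tr\Gamma^\e_\ini(x,x)$ are tight on $\R^3$.
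\end{enumerate}
The data of the limit system are
\begin{equation}\label{eq:data}
W_\pm^\ini=\Pi_\pm W_\ini\Pi_\pm,\quad f_\pm^\ini=\tr W^\ini_\pm,\quad
E_\ini=\nabla\Delta^{-1}\!\int\tr W_\ini\,dv-\dot A_\ini,\quad B_\ini=\nabla\times A_\ini .
\end{equation}

\begin{definition}\label{def}
A \emph{weak solution} of \eqref{eq:VM} on $[0,T]$ is a solution in the sense of distributions such that $f_\pm$ is weakly continuous in $t$ with values in $L^2(\R^6)$ and
\[
f_\pm\in L^\infty_{t,x,v},\qquad\jb v^{2N}f_\pm\in L^\infty_tL^1_{x,v},\qquad (E,B)\in C_tL^2_x\cap L^\infty_tH^1_x .
\]
For \eqref{eq:VM}--\eqref{eq:spin} we require the same of $W_\pm$. A weak solution of \eqref{eq:VM} is \emph{regular} if also $(E,B)\in L^\infty_{t,x}$ and $\jb v^5\nabla_vf_\pm\in L^\infty_tL^3_xL^2_v$.
\end{definition}

Our first theorem gives uniform existence and the semi-classical limit.

\begin{theorem}\label{thm:1}
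Assume \textup{(H1)--(H3)}. There is $T>0$, depending only on $C_0$, such that for every $\e\in(0,1]$ the solution of \eqref{eq:DM} exists on $[0,T]$, with $(E^\e,B^\e)$ bounded in $L^\infty([0,T],H^1)$ uniformly in $\e$. Every sequence $\e\to0$ has a subsequence along which the following holds, for a weak solution $(W_\pm,E,B)$ of \eqref{eq:VM}--\eqref{eq:spin} with data \eqref{eq:data}.
\begin{enumerate}[(a)]
\item $(E^\e,B^\e)\to(E,B)$ in $C([0,T],L^2)$, and $(\rho^\e,J^\e)\to(\rho,J)$ weakly$^*$ in $L^\infty([0,T],L^2)$.
\item $W^\e\to W:=W_++W_-$ weakly$^*$ in $L^\infty([0,T],L^2(\R^6))$, and $\Pi_\pm W^\e(t)\Pi_\pm\to W_\pm(t)$ weakly in $L^2(\R^6)$, uniformly in $t$.
\item If $W^\e(0)\to W_\ini$ strongly in $L^2$ and $[h,W_\ini]=0$, then $W^\e\to W$ strongly in $L^2([0,T]\times\R^6)$.
\end{enumerate}
\end{theorem}

The second theorem extends the limit to the lifespan of the classical solution.

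\begin{theorem}\label{thm:2}
Assume \textup{(H1)--(H3)}. Let $T>0$ be any time such that \eqref{eq:VM} has a regular solution on $[0,T]$ with data \eqref{eq:data}. Then for all small $\e$ the solution of \eqref{eq:DM} exists on $[0,T]$. Statements \textup{(a)--(c)} of Theorem \ref{thm:1} hold on $[0,T]$ without extraction of a subsequence, and $(\tr W_\pm,E,B)$ is the given regular solution.
\end{theorem}

The proofs use a result for prescribed, rough, $\e$-dependent potentials. It gives the limit equations of \cite[Theorems 1 and 2]{GLMMS} with $H^1$ in place of $H^s$, $s>5/2$.

\begin{theorem}\label{thm:3}
Let $A^\e\in H^1_\loc([0,T]\times\R^3)$ and $A_0^\e\in L^2([0,T],H^1_\loc)$ be real. Assume that $(E^\e,B^\e)\to(E,B)$ in $L^2_\loc([0,T]\times\R^3)$, and that $(E^\e,B^\e)$ is bounded in $L^2([0,T]\times\{|x-x_0|<1\})$ uniformly in $\e$ and $x_0$. Let $R^\e=(R^\e)^*$ be weakly continuous in $t$ with values in $\mathfrak S^2$, with a kernel solving $i\e\partial_tR^\e=[H,R^\e]$ in the sense of distributions. Suppose that $\|R^\e(t)\|^2_{\mathfrak S^2}\le C\e^3$ and $W^\e(0)\rightharpoonup W_\ini$ in $L^2$.

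Then statement \textup{(b)} of Theorem \ref{thm:1} holds along a subsequence, and $W_\pm$ solves \eqref{eq:spin} with $W_\pm(0)=\Pi_\pm W_\ini\Pi_\pm$. If moreover $A^\e\to A$ in $L^2_\loc$, the ordinary Wigner transforms converge weakly$^*$ to $W(t,x,\xi-A(t,x))$.
\end{theorem}

\begin{remark}
The bound $\Gamma^\e_\ini\le C_0\e^3$ is the Pauli principle for about $\e^{-3}$ fermions. Like the Hilbert--Schmidt condition of \cite{GLMMS}, which follows from (H1), it excludes normalized pure states. Every bounded Hermitian $W_\ini$ with $\jb v^{2N}W_\ini\in L^1$, together with any divergence-free $(A_\ini,\dot A_\ini)\in H^2\times H^1$, is the limit of data satisfying (H1)--(H3); see Appendix \ref{app:C}. We do not obtain a convergence rate.
\end{remark}

\begin{remark}
If $R^\e_\ini\ge0$, then $W_\pm\ge0$. We allow both signs in order to include holes. Indeed, $\tilde f(t,x,v)=-f_-(t,x,-v)$ solves the Vlasov equation with velocity $\hat v$ and force $-(E+\hat v\times B)$, and $(\rho,J)=\int(1,\hat v)(f_+-\tilde f)\,dv$. So for $f_+\ge0\ge f_-$, \eqref{eq:VM} is the usual system for an electron--positron plasma.
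\end{remark}

\begin{remark}
A $C^2$ solution of \eqref{eq:VM} with $f_\pm$ compactly supported in $[0,T]\times\R^6$ and initial fields in $H^2$ is regular. By Theorem \ref{thm:2}, any global existence theorem in this class yields the semi-classical limit on every bounded time interval. For one species and large data, global existence of smooth solutions is announced in the preprint \cite{OAI}. Nothing below depends on it.
\end{remark}

\subsection{Notation}

We write $\tr$ for the trace on $\mathbb C^4$ and $\Tr$ for the trace on $\mathfrak H$. The anticommutator is $[\cdot,\cdot]_+$, and repeated indices are summed. The Fourier transform in $x$ is $\widehat Z(k)$, and $\omega=k/|k|$. We put $g^{(j)}=(\e\nabla)^jg$, the collection of all scaled derivatives of order $j$. The Littlewood--Paley projections are $P_\lambda$, $\lambda=1,2,4,\dots$, where $P_1$ collects the frequencies $|k|\lesssim1$. We abbreviate
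\[
\Lambda=\jb{\e\lambda},\qquad m=2N+3=203,\qquad r_i=\frac m{i+1}\quad(0\le i\le N-1).
\]
Constants $C$ never depend on $\e$ or $\lambda$. We drop the superscript $\e$ when $\e$ is fixed.

\section{Proof of the main theorems}

\subsection{Outline of the proof}

Section \ref{sec:prelim} contains the existence theory at fixed $\e$, an interpolation inequality and the normal form. In Section \ref{sec:uniform} we introduce a norm $\cQ$ of the potentials. A bound on $\cQ$ propagates the moments of the state. Through the normal form, the moments then control the field in norms strictly stronger than $\cQ$. This closes a continuity argument.

Theorem \ref{thm:3} is proved in Section \ref{sec:3}, and Theorem \ref{thm:1} in Section \ref{sec:1}. In Section \ref{sec:2} we prove weak--strong uniqueness for \eqref{eq:VM}. It shows that $\cQ$ is asymptotically bounded in terms of the regular solution, which gives Theorem \ref{thm:2}.

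\subsection{Preliminaries}\label{sec:prelim}

Besides Bernstein's inequalities we use three standard facts.
\begin{enumerate}[(F1)]
\item If $\mathfrak m(k)$ is homogeneous of degree $-1$, $\lambda\ge2$ and $1\le p\le\infty$, then
\[
\|P_\lambda\mathfrak m(-i\nabla)\|_{L^p\to L^p}\le C\lambda^{-1}\|\mathfrak m\|_{C^2(\mathbb S^2)} .
\]
This follows by scaling from $\|\widehat g\|_{L^1(\R^3)}\le C\|g\|_{H^2}$.
\item The Strichartz estimate \cite{GV}, together with H\"older's inequality in time, gives
\[
\|P_\lambda e^{\pm it|\nabla|}g\|_{L^2([0,T],L^r)}\le C_{r,T}\,\lambda^{1-2/r}\|P_\lambda g\|_{L^2}\qquad(2\le r<\infty,\ \lambda\ge2).
\]
\item Renormalization \cite{DL}: let $b\in L^1_tW^{1,1}_\loc$ be divergence free, and let $g\in L^\infty$ be a real solution of $\partial_tg+b\cdot\nabla g=S\in L^1_\loc$ with datum $g_\ini$. Then $\partial_tg^2+b\cdot\nabla g^2=2gS$, with datum $g_\ini^2$.
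\end{enumerate}

Diagonalizing the nonnegative operators $\frac12(\Gamma_\ini\pm R_\ini)$, we find spinors $\Psi_n(0)$ and signs $s_n$ such that, at $t=0$,
\begin{equation}\label{eq:Psi}
R=\sum_ns_n|\Psi_n\rangle\langle\Psi_n|,\qquad\Gamma=\sum_n|\Psi_n\rangle\langle\Psi_n| .
\end{equation}
We regard $\Psi=(\Psi_n)$ as a function with values in $\ell^2(\mathbb C^4)$ and set $M=\sum_{j\le N}\|\Psi^{(j)}\|^2_{L^2}$. This is comparable to $\Tr(D^N\Gamma D^N)$. By the solution of \eqref{eq:DM} we mean the one constructed next.

\begin{proposition}\label{prop:exist}
Fix $\e$ and assume \textup{(H1), (H2)}. The system \eqref{eq:DM}, with $R$ given by \eqref{eq:Psi} and $i\e\partial_t\Psi=H\Psi$, has a unique maximal solution
\[
(\Psi,A,\partial_tA)\in C([0,T^*_\e),H^N\times H^{N+1}\times H^N).
\]
If $T^*_\e<\infty$, then $M$ is unbounded on $[0,T_\e^*)$. Moreover $\Gamma(t)\le C_0\e^3$, $\|R(t)\|^2_{\mathfrak S^2}=\|R_\ini\|^2_{\mathfrak S^2}\le C\e^3$, and
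\begin{equation}\label{eq:cone}
\int_{|x|>L+t}|\Psi(t)|^2\,dx\le\int_{|x|>L}|\Psi(0)|^2\,dx\qquad(L>0).
\end{equation}
\end{proposition}

\begin{proof}
The free Dirac and wave equations generate strongly continuous groups on this space. Since $H^N$ is an algebra and $\|A_0\|_{L^\infty}+\|\nabla A_0\|_{H^N}\le C\|\rho\|_{L^1\cap H^N}$, the nonlinearity is Lipschitz on bounded sets. The contraction principle gives a maximal solution. If $M$ stays bounded, so does $\|J\|_{H^N}$, and then so does $(A,\partial_tA)$ on bounded time intervals. This is the blow-up criterion.

The potentials are continuous in time with values in $L^\infty$, so $H(t)$ has a unitary propagator. It conjugates $R_\ini$ to $R(t)$ and $\Gamma_\ini$ to $\Gamma(t)$. Finally, $|\Psi|^2$ satisfies a continuity equation whose flux $\sum_n\Psi_n^*\alpha\Psi_n$ has length at most $|\Psi|^2$. This gives \eqref{eq:cone}.
\end{proof}

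The following inequality is of Lieb--Thirring type, cf.\ \cite{LP,Laf}. The proof is Rumin's argument \cite{Rumin}.

\begin{lemma}\label{lem:LT}
If $\Gamma\le C_0\e^3$, $0\le j\le N$ and $2\le p\le\frac{2m}{2j+3}$, then $\|\Psi^{(j)}\|_{L^p}\le CM^{1/p}$.
\end{lemma}

\begin{proof}
The case $p=2$ is trivial, so by interpolation we may take $j<N$ and $p=2m/(2j+3)$. For $s>0$ split $\Psi^{(j)}=\Psi^{(j)}_{\le s}+\Psi^{(j)}_{>s}$ according to whether $|\e k|\le s$ or $|\e k|>s$. Each component of $\Psi^{(j)}_{n,\le s}(x)$ has the form $\langle g_x,\Psi_n\rangle$ with $\|g_x\|^2\le C\e^{-3}s^{2j+3}$. Since $\sum_n|\langle g_x,\Psi_n\rangle|^2=\langle g_x,\Gamma g_x\rangle$, we get $|\Psi^{(j)}_{\le s}(x)|\le Cs^{j+3/2}$. By Plancherel's theorem,
\[
CM\ge\int_0^\infty s^{2(N-j)-1}\|\Psi^{(j)}_{>s}\|^2_{L^2}\,ds
\ge\int\!\!\int_0^\infty s^{2(N-j)-1}\big(|\Psi^{(j)}(x)|-Cs^{j+3/2}\big)_+^2\,ds\,dx .
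\]
The inner integral is a positive constant times $|\Psi^{(j)}(x)|^{2m/(2j+3)}$.
\end{proof}

We turn to the normal form. For matrix-valued $Z(x,y)$ let
\[
\|Z\|_{j,p}=\sup_y\,\jb y^{-N}\sum_{|\mu|+|\nu|\le j}\|(\e\partial_x)^\mu\partial_y^\nu Z(\cdot,y)\|_{L^p_x}.
\]

\begin{lemma}\label{lem:normal}
For $\sigma=\pm1$ there is a linear map $\cT_\sigma$, from matrix-valued functions of $(x,y)$ to vector fields on $\R^3_x$, with the following properties.
\begin{enumerate}[(a)]
\item For $\lambda\ge2$, $j\ge0$ and $1\le p\le\infty$,
\[
\Lambda^j\|P_\lambda\cT_\sigma Z\|_{L^p}\le C_j\lambda^{-1}\|Z\|_{j+8,p},\qquad\|\nabla\cT_\sigma Z\|_{L^2}\le C\|Z\|_{8,2}.
\]
\item For the solution of Proposition \ref{prop:exist} and $\lambda\ge2$,
\begin{equation}\label{eq:normal}
P_\lambda J=(\partial_t-i\sigma|\nabla|)P_\lambda\cT_\sigma K-P_\lambda\cT_\sigma\cN .
\end{equation}
\end{enumerate}
\end{lemma}

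\begin{proof}
\emph{An algebraic identity.} Fix $k\ne0$ and $v$, and put $\eta=\e|k|$. Let $h_L$ be left multiplication by $h(v')$ and $h_R$ right multiplication by $h(v'')$. These operators commute, and $\cL=h_L-h_R$. Set
\[
a'=v'\cdot\omega,\quad a''=v''\cdot\omega,\quad d=1+|v\times\omega|^2,\quad c=1+v'\cdot v''.
\]
Since $v'-v''=\eta\omega$, we have
\[
a'-a''=\eta,\qquad h_L^2=d+a'^2,\qquad h_R^2=d+a''^2,\qquad c=d+a'a''.
\]
With $\mathcal U=a''h_L+a'h_R$, it follows that
\begin{align*}
(c+h_Lh_R)\cL&=(c-h_R^2)h_L+(h_L^2-c)h_R=\eta\,\mathcal U,\\
\mathcal U\cL&=a''h_L^2-a'h_R^2+\eta h_Lh_R=\eta\,(a'a''-d+h_Lh_R).
\end{align*}
Therefore $\mathcal P_\sigma:=\sigma(c+h_Lh_R)-\mathcal U$ satisfies
\begin{equation}\label{eq:key}
\mathcal P_\sigma(\cL+\sigma\e|k|)=\eta(c+h_Lh_R)-\mathcal U\cL=2\e|k|\,(1+|v\times\omega|^2).
\end{equation}
Note that $\mathcal P_\sigma$ is a polynomial of degree two in $(v,\e k)$, with coefficients affine in $\omega$. From now on we read $v$ as $-i\nabla_y$, so that \eqref{eq:key} is an identity between differential operators in $y$.

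\emph{Definition of $\cT_\sigma$.} Let
\[
\kappa(\omega,y)=\frac1{(2\pi)^3}\int\frac{e^{-iv\cdot y}\,dv}{\jb v^6\,(1+|v\times\omega|^2)} .
\]
All derivatives of $z\mapsto(1+|z|^2)^{-1}$ are bounded. Hence, after at most two derivatives in $\omega$ and any number in $v$, the amplitude is $O(\jb v^{-4})$, which is integrable. Integration by parts gives
\begin{equation}\label{eq:kappa}
\|\kappa(\cdot,y)\|_{C^2(\mathbb S^2)}\le C_n\jb y^{-n}\qquad\text{for every }n.
\end{equation}
By Fourier inversion and a cut-off argument,
\begin{equation}\label{eq:fund}
\int\kappa(\omega,y)\,(1-\Delta_y)^3\big(1+|(-i\nabla_y)\times\omega|^2\big)g(y)\,dy=g(0)
\end{equation}
for every $g\in C^8$ whose derivatives grow at most polynomially. We define
\[
\widehat{\cT_\sigma Z}(k)=\frac i{2|k|}\int\kappa(\omega,y)\,\tr\big(\alpha\,(1-\Delta_y)^3\mathcal P_\sigma\widehat Z(k,y)\big)\,dy .
\]

\emph{Proof of (a).} The definition can be written as
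\[
\cT_\sigma Z=\sum_{|\mu|+|\nu|\le8}\int\mathfrak m_{\mu\nu}(-i\nabla_x,y)\,(\e\partial_x)^\mu\partial_y^\nu Z(\cdot,y)\,dy .
\]
The multipliers $\mathfrak m_{\mu\nu}(k,y)$ are independent of $\e$, homogeneous of degree $-1$ in $k$, and obey \eqref{eq:kappa}. For $j=0$, the claims follow from Minkowski's inequality together with (F1), respectively Plancherel's theorem. Since $\cT_\sigma$ commutes with $\e\partial_x$, Bernstein's inequalities give the case $j>0$.

\emph{Proof of (b).} By \eqref{eq:DW},
\[
(\partial_t-i\sigma|k|)\widehat K=-\frac i\e(\cL+\sigma\e|k|)\widehat K+\widehat\cN .
\]
For fixed $\e$ the norms $\|K\|_{9,1}$ and $\|\cN\|_{8,1}$ are locally bounded in time, so we may apply the integral defining $\cT_\sigma$. By \eqref{eq:key} and \eqref{eq:fund}, the first term on the right gives $\tr(\alpha\widehat K(k,0))=\widehat J(k)$.
\end{proof}

\subsection{Uniform estimates}\label{sec:uniform}

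Let $G=(\nabla A,\partial_tA,\nabla A_0)$. The components of $E$ and $B$ are linear combinations of those of $G$. Define
\begin{gather*}
q(t)=\sum_{i=0}^{N-1}\|G^{(i)}(t)\|_{L^{r_i}},\qquad a(t)=\sum_{j=0}^{88}\|A^{(j)}(t)\|_{L^\infty},\\
\cQ(t)=\int_0^tq(s)\,ds+\sup_{s\le t}a(s).
\end{gather*}
These functions are continuous on $[0,T^*_\e)$. By (H2) and Sobolev embedding, $\cQ(0)=a(0)\le C_1$ with $C_1$ depending only on $C_0$.

\begin{proposition}\label{prop:apriori}
Assume \textup{(H1), (H2)}. Let $\tau\le T$, $\tau<T_\e^*$ and $\cQ(\tau)\le Q$. Put $\delta=1/200$. There is $C=C(C_0,T,Q)$ such that, on $[0,\tau]$,
\begin{gather}
M+\|K\|_{88,2}+\|A\|_{L^2}+\|G\|_{H^1}+\|\partial_tG\|_{L^2}\le C,\label{eq:ap1}\\
\sum_{i=0}^{N-1}\|P_\lambda G^{(i)}\|_{L^2_tL^{r_i}_x}+\sum_{j=0}^{88}\|P_\lambda A^{(j)}\|_{L^\infty_{t,x}}\le C\lambda^{-\delta}\qquad\text{for all }\lambda,\label{eq:ap2}\\
\cQ(t)-\cQ(s)\le C(t-s)^{\delta/2}\qquad(0\le s\le t\le\tau).\label{eq:ap3}
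\end{gather}
\end{proposition}

\begin{proof}
\emph{Step 1: moments.} For $|\mu|\le N$, the Leibniz rule gives
\[
\e^{-1}\big|[(\e\partial)^\mu,H]\Psi\big|\le C\sum_{i+j\le N-1}|G^{(i)}|\,|\Psi^{(j)}| .
\]
Define $p_i$ by $\frac1{p_i}=\frac12-\frac1{r_i}=\frac{2N+1-2i}{2m}$. If $i+j\le N-1$, then $2\le p_i\le\frac{2m}{2j+3}$. By H\"older's inequality and Lemma \ref{lem:LT}, the $L^2$ norm of the sum is at most $Cq\,(1+M^{1/2})$. Duhamel's formula for the unitary propagator now gives
\[
M(t)^{1/2}\le CM(0)^{1/2}+C\int_0^tq\,(1+M^{1/2})\,ds ,
\]
and $M\le C$ by Gr\"onwall's lemma.

\emph{Step 2: densities and kernels.} Let $j_1+j_2\le j\le N$. By Lemma \ref{lem:LT}, a product of translates of $|\Psi^{(j_1)}|$ and $|\Psi^{(j_2)}|$ is bounded in $L^p$ for $1\le p\le\frac m{j+3}$. Hence $\rho$ and $J$ are bounded in $L^1\cap L^2$, and
\begin{equation}\label{eq:rhoJ}
\Lambda^j\|P_\lambda(\rho,J)\|_{L^p}\le C\qquad\big(j\le N,\ 1\le p\le\tfrac m{j+3}\big).
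\end{equation}
Since $a\le Q$, any derivative $(\e\partial_x)^\mu\partial_y^\nu$ of order $j\le88$ of the phase $e^{-iy\cdot\bar A}$ is bounded by $C\jb y^j$. On the factors $\Psi_n(x\pm\frac{\e y}2)$, both $\e\partial_x$ and $\partial_y$ act as multiples of $\e\nabla$. Thus, for $|\mu|+|\nu|\le j\le88$,
\begin{equation}\label{eq:Kbound}
\|(\e\partial_x)^\mu\partial_y^\nu K(\cdot,y)\|_{L^p}\le C\jb y^{j}\qquad\big(1\le p\le\tfrac m{j+3}\big).
\end{equation}
In particular $\|K\|_{88,2}\le C$, because $m/91>2$.

Consider now a derivative of $\cN$ of order at most $88$. Suppose that $i$ derivatives fall on the field and $j$ on $K$. The field factor has $L^{r_i}_x$ norm at most $Cq$, uniformly in $y$. The other factor is bounded in $L^{p_i}_x$ by \eqref{eq:Kbound}, since $p_i\le\frac m{j+3}$ is equivalent to $i+j+4\le m/2$. The total growth in $y$ is at most $\jb y^{89}$. Therefore
\begin{equation}\label{eq:Nbound}
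\int_0^\tau\|\cN(t)\|_{88,2}\,dt\le C\int_0^\tau q\,dt\le C .
\end{equation}

\emph{Step 3: the field in $L^2$.} The half waves $u_\sigma=(\partial_t+i\sigma|\nabla|)A$ solve $(\partial_t-i\sigma|\nabla|)u_\sigma=\PP J$, so that
\begin{equation}\label{eq:duh}
u_\sigma(t)=e^{i\sigma t|\nabla|}u_\sigma(0)+\int_0^te^{i\sigma(t-s)|\nabla|}\PP J(s)\,ds .
\end{equation}
Both $\nabla A$ and $\partial_tA$ are obtained from $u_{\pm1}$ by Riesz transforms. From \eqref{eq:duh} and $\|\nabla A_0\|_{L^2}\le C\|\rho\|_{L^{6/5}}$ we get $\|G\|_{L^2}+\|A\|_{L^2}\le C$. This proves \eqref{eq:ap2} for $\lambda=1$.

Let $\lambda\ge2$. By \eqref{eq:normal},
\begin{multline}\label{eq:duh2}
P_\lambda u_\sigma(t)=P_\lambda\PP\cT_\sigma K(t)+e^{i\sigma t|\nabla|}P_\lambda\big(u_\sigma(0)-\PP\cT_\sigma K(0)\big)\\
-\int_0^te^{i\sigma(t-s)|\nabla|}P_\lambda\PP\cT_\sigma\cN(s)\,ds .
\end{multline}
We sum over $\lambda\ge2$ and use the second estimate of Lemma \ref{lem:normal}(a), with (H2), \eqref{eq:Kbound} and \eqref{eq:Nbound}. This gives $\|u_\sigma\|_{H^1}\le C$. Also $\|\nabla^2A_0\|_{L^2}=\|\rho\|_{L^2}$. Since $\partial_t^2A=\Delta A+\PP J$ and $\partial_t\nabla A_0=-(1-\PP)J$, we have proved \eqref{eq:ap1}.

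We next record two dyadic bounds:
\[
\Lambda^{80}\|P_\lambda u_\sigma(t)\|_{L^2}\le C\lambda^{-1},\qquad
\Lambda^{100}\|P_\lambda u_\sigma(t)\|_{L^2}\le C\lambda^{9/(2m)} .
\]
The first follows from \eqref{eq:duh2} and the first estimate of Lemma \ref{lem:normal}(a). The second follows from \eqref{eq:duh} and \eqref{eq:rhoJ} with $j=N$, by Bernstein's inequality from $L^{m/(N+3)}$ to $L^2$. Taking geometric means,
\begin{equation}\label{eq:interp}
\Lambda^{100-l}\|P_\lambda u_\sigma(t)\|_{L^2}\le C\lambda^{-l/20+9/(2m)}\qquad(0\le l\le20).
\end{equation}

\emph{Step 4: proof of \eqref{eq:ap2} for $\lambda\ge2$.} Let first $i\le80$. We estimate the last two terms of \eqref{eq:duh2} by (F2) and Minkowski's inequality. For the first term we use Lemma \ref{lem:normal}(a) and \eqref{eq:Kbound} with $p=m/(i+11)$, and then Bernstein's inequality from $L^p$ to $L^{r_i}$. The result is
\[
\Lambda^i\|P_\lambda u_\sigma\|_{L^2_tL^{r_i}_x}\le C\big(\lambda^{-2/r_i}+\lambda^{-1+30/m}\big)\le C\lambda^{-2/203}.
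\]
Let next $i=100-l$ with $1\le l\le19$. Bernstein's inequality from $L^2$ to $L^{r_i}$ costs $\lambda^{3(2l+1)/(2m)}$, so \eqref{eq:interp} gives
\[
\Lambda^i\|P_\lambda u_\sigma\|_{L^\infty_tL^{r_i}_x}\le C\lambda^{-l/20+(6+3l)/m}\le C\lambda^{-l(1/20-9/203)}\le C\lambda^{-\delta}.
\]
For the Coulomb field and any $i\le N-1$, \eqref{eq:rhoJ} gives
\[
\Lambda^i\|P_\lambda\nabla A_0\|_{L^{r_i}}\le C\lambda^{-1+6/m}\Lambda^i\|P_\lambda\rho\|_{L^{m/(i+3)}}\le C\lambda^{-1+6/m}.
\]
Finally, by \eqref{eq:interp} with $l=12$,
\[
\Lambda^{88}\|P_\lambda A\|_{L^\infty}\le C\lambda^{1/2}\sum_\sigma\Lambda^{88}\|P_\lambda u_\sigma\|_{L^2}\le C\lambda^{-1/10+9/406}.
\]
All these exponents are at most $-\delta$.

\emph{Step 5: proof of \eqref{eq:ap3}.} Summing \eqref{eq:ap2} over $\lambda$ gives $\|q\|_{L^2(0,\tau)}\le C$, so $\int_s^tq\le C(t-s)^{1/2}$. By Step 3, $\Lambda^{88}\|P_\lambda\partial_tA\|_{L^2}\le C$ for all $\lambda$. Together with \eqref{eq:ap2} this yields
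\[
|a(t)-a(s)|\le C\sum_\lambda\min\big(\lambda^{-\delta},\lambda^{3/2}|t-s|\big)\le C|t-s|^{\delta/2}.\qedhere
\]
\end{proof}

For $T>0$ and $Q\ge C_1+1$ define
\begin{equation}\label{eq:Teps}
T_\e=\sup\{t\le T:\ t<T_\e^*,\ \cQ^\e(t)\le Q\}.
\end{equation}
By \eqref{eq:ap1} and the blow-up criterion, $T_\e<T_\e^*$. If $T_\e<T$, then $\cQ^\e(T_\e)=Q$ by continuity, and \eqref{eq:ap3} gives $1\le CT_\e^{\delta/2}$. In all cases
\begin{equation}\label{eq:time}
T_\e\ge\tau_0(C_0,T,Q)>0 .
\end{equation}

\subsection{Proof of Theorem \ref{thm:3}}\label{sec:3}

The families $K^\e$ and $W^\e$ are bounded in $L^\infty_tL^2$. Along a subsequence they have weak$^*$ limits $K$ and $W$. By \eqref{eq:DW} and \eqref{eq:L},
\begin{equation}\label{eq:Weq}
\partial_tW^\e+\frac i\e[h,W^\e]+\frac12[\alpha_l,\partial_{x_l}W^\e]_+=n^\e,\qquad n^\e=\frac1{(2\pi)^3}\int\cN^\e e^{-iv\cdot y}\,dy .
\end{equation}

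Let $\Phi\in C_c^\infty(\R^6_{x,v})$ be matrix-valued. Its Fourier transform $\check\Phi(x,y)$ in $v$ has compact support in $x$ and decays rapidly in $y$. Fix a ball $\mathcal B$ containing the $x$-support. For each $y$,
\[
\bar E^\e\to E,\qquad \bar B^\e_1\to\tfrac12B,\qquad\bar B_2^\e\to\tfrac12B\qquad\text{in }L^2([0,T]\times\mathcal B),
\]
and these norms are bounded uniformly in $y$ and $\e$. By dominated convergence, the products of the averaged fields with $y\check\Phi$ converge strongly in $L^2_{t,x,y}$. Pairing them with $K^\e$, we find that $\langle\Phi,n^\e(t)\rangle$ is bounded in $L^2(0,T)$, and that
\[
n^\e\to-E\cdot\nabla_vW-\tfrac12[(\alpha\times B)_l,\partial_{v_l}W]_+
\]
in the sense of distributions.

Multiplying \eqref{eq:Weq} by $\e$ now gives $[h,W]=0$. That is, $W=W_++W_-$ with $W_\pm=\Pi_\pm W\Pi_\pm$.

If $\Phi=\Pi_\pm\Phi\Pi_\pm$, then $\langle\Phi,[h,W^\e]\rangle=0$. Hence $t\mapsto\langle\Phi,W^\e(t)\rangle$ is bounded in $H^1(0,T)$. By the Arzel\`a--Ascoli theorem and density, $\Pi_\pm W^\e(t)\Pi_\pm\rightharpoonup W_\pm(t)$ uniformly in $t\in[0,T]$. This identifies the initial value. The limit of \eqref{eq:Weq} against such $\Phi$ is
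\begin{equation}\label{eq:proj}
\begin{gathered}
\Pi_\pm(\mathcal DW)\Pi_\pm=0,\qquad\text{where}\\
\mathcal DW=\partial_tW+\tfrac12[\alpha_l,\partial_{x_l}W]_++E\cdot\nabla_vW+\tfrac12[(\alpha\times B)_l,\partial_{v_l}W]_+ .
\end{gathered}
\end{equation}
Appendix \ref{app:B} shows that this is \eqref{eq:spin}.

Suppose finally that $A^\e\to A$ in $L^2_\loc$. Then the unimodular functions $e^{iy\cdot\bar A^\e}$ converge locally in measure to $e^{iy\cdot A}$. Hence $e^{iy\cdot\bar A^\e}K^\e\rightharpoonup e^{iy\cdot A}K$. Taking the Fourier transform in $y$ gives the last assertion, which in the scalar case is the argument of \cite{GM2}. \qed

\begin{remark}
Equation \eqref{eq:proj} is equivalent to $\mathcal DW=-i[h,Y]$ with $Y=\frac i{4\jb v^2}[h,\mathcal DW]$. This is the Lagrange multiplier formulation of \cite{GLMMS}, written in the variable $v=\xi-A$.
\end{remark}

\subsection{Proof of Theorem \ref{thm:1}}\label{sec:1}

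Take $T=1$ and $Q=C_1+1$ in \eqref{eq:Teps}. Then \eqref{eq:time} and \eqref{eq:ap1} give the uniform existence time and the $H^1$ bound. The rest of the theorem is contained in the following proposition.

\begin{proposition}\label{prop:compact}
Assume \textup{(H1)--(H3)}. Suppose that $\tau<T^*_\e$ and $\cQ^\e(\tau)\le Q$ along a sequence $\e\to0$. Then, along a subsequence, $A^\e\to A$ and $G^\e\to G$ in $C([0,\tau],L^2)$. Moreover \textup{(a)--(c)} of Theorem \ref{thm:1} hold on $[0,\tau]$, for a weak solution with data \eqref{eq:data}.
\end{proposition}

\begin{proof}
\emph{Compactness of the fields.} The functions $\rho^\e(t)$ and $J^\e(t)$ are bounded in $L^1\cap L^2$ and dominated by $|\Psi^\e(t)|^2$. By (H3) and \eqref{eq:cone} their tails are uniformly small in $L^1$, hence in $L^{6/5}\subset\dot H^{-1}$. By Rellich's theorem they lie in a compact subset of $\dot H^{-1}$. So $\nabla A_0^\e(t)$ lies in a compact subset of $L^2$.

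For the same reason, the integral in \eqref{eq:duh} lies in a compact subset of $H^{-1}$. It is bounded in $H^1$ by \eqref{eq:ap1} and (H2), so it lies in a compact subset of $L^2$. The free term in \eqref{eq:duh} converges by (H3). Since $\partial_tG^\e$ is bounded in $L^2$, the Arzel\`a--Ascoli theorem gives $G^\e\to G$ in $C_tL^2$ along a subsequence. Integrating in time, $A^\e\to A$ in $C_tL^2$. The limit $A$ belongs to $L^\infty_tH^2_x\subset L^\infty_{t,x}$.

\emph{The limit equations.} Theorem \ref{thm:3} now gives (b) and \eqref{eq:spin}. By Lemma \ref{lem:husimi} in Appendix \ref{app:C} and the boundedness of $A$, the matrices $W_\pm$ satisfy the bounds of Definition \ref{def}.

By \eqref{eq:ap1}, $K^\e$ is bounded in $H^2(\{|y|<1\},L^2_{t,x})$. Evaluation at $y=0$ is continuous on this space. Thus $K^\e|_{y=0}\rightharpoonup K|_{y=0}=\int W\,dv$. Since $\Pi_\pm\alpha\Pi_\pm=\pm\hat v\,\Pi_\pm$, we obtain
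\[
\rho^\e\rightharpoonup\int(f_++f_-)\,dv,\qquad J^\e\rightharpoonup\int\tr(\alpha W)\,dv=\int\hat v(f_+-f_-)\,dv .
\]
The same argument at $t=0$ shows that $\rho^\e(0)\rightharpoonup\int\tr W_\ini\,dv$, which identifies $E_\ini$. Maxwell's equations are linear and pass to the limit. This proves (a).

\emph{Strong convergence.} The vector field $(\pm\hat v,F^{\mathrm L}_\pm)$ is divergence free and belongs to $L^\infty_tH^1_\loc$. We apply (F3) to the real and imaginary parts of the entries of $W_\pm$. As $\tr(W_\pm[\Omega_\pm,W_\pm])=0$, the function $\tr W_\pm^2$ solves the Vlasov equation. Its flux is integrable, because $\int\tr W_\pm^2\,dv\in L^\infty_t(L^1\cap L^2)$ by \eqref{eq:classinterp} below. Hence
\begin{equation}\label{eq:L2cons}
\|W_\pm(t)\|_{L^2}=\|W_\pm(0)\|_{L^2}\qquad\text{for a.e. }t.
\end{equation}
Under the hypotheses of (c), it follows that $\|W^\e(t)\|_{L^2}=\|W^\e(0)\|_{L^2}\to\|W_\ini\|_{L^2}=\|W(t)\|_{L^2}$. Weak convergence and convergence of the norms give (c).
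\end{proof}

We have used the following elementary bound. If $|g|\le C$, splitting the $v$-integral at a suitable radius gives $\int\jb v^{10}|g|\,dv\le C(\int\jb v^{2N}|g|\,dv)^{13/m}$. Consequently
\begin{equation}\label{eq:classinterp}
g\in L^\infty,\quad\jb v^{2N}g\in L^1_{x,v}\qquad\Longrightarrow\qquad\int\jb v^{10}|g|^2\,dv\in L^1_x\cap L^2_x .
\end{equation}

\subsection{Proof of Theorem \ref{thm:2}}\label{sec:2}

\begin{lemma}\label{lem:unique}
A weak solution $(f_\pm,E,B)$ and a regular solution $(f^0_\pm,E^0,B^0)$ of \eqref{eq:VM} with the same data coincide. The solution $W_\pm$ of \eqref{eq:spin} in the class of Definition \ref{def} is then determined by its initial value.
\end{lemma}

\begin{proof}
Let $g_\pm=f_\pm-f^0_\pm$, and denote the differences of the other quantities by a tilde. Put $w=\jb v^5$ and
\[
X(t)=\sum_\pm\|wg_\pm(t)\|_{L^2},\qquad Z(t)=\|(\tilde E,\tilde B)(t)\|_{H^1}.
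\]
Both are bounded. By \eqref{eq:classinterp}, $wf_\pm$ and $wg_\pm$ are bounded in $L^3_xL^2_v$. We have
\[
\partial_tg_\pm\pm\hat v\cdot\nabla_xg_\pm+F^{\mathrm L}_\pm\cdot\nabla_vg_\pm=-\tilde F^{\mathrm L}_\pm\cdot\nabla_vf^0_\pm .
\]
We apply (F3) and test with $w^2$ times a cut-off, which \eqref{eq:classinterp} allows us to remove. Using $|\nabla w^2|\le Cw^2$ and $F^{\mathrm L}_\pm=F^{\mathrm L,0}_\pm+\tilde F^{\mathrm L}_\pm$, we get, for a.e.\ $t$,
\begin{align*}
X(t)^2&\le C\int_0^t\Big(X^2+X\,\|(\tilde E,\tilde B)\|_{L^6}\sum_\pm\big(\|wg_\pm\|_{L^3_xL^2_v}+\|w\nabla_vf^0_\pm\|_{L^3_xL^2_v}\big)\Big)ds\\
&\le C\int_0^t(X^2+Z^2)\,ds .
\end{align*}

It remains to bound $Z$. Since $\|(\tilde\rho,\tilde J)\|_{L^2}\le CX$, Maxwell's equations give
\[
\|(\tilde E,\tilde B)(t)\|_{L^2}\le C\int_0^tX\,ds,\qquad\|\nabla(1-\PP)\tilde E\|_{L^2}\le CX .
\]
The transverse fields are determined by $\tilde u_\sigma=-\PP\tilde E+i\sigma|\nabla|^{-1}\nabla\times\tilde B$, which solves $(\partial_t-i\sigma|\nabla|)\tilde u_\sigma=\PP\tilde J$ with zero data. We use the classical division argument of \cite{BGP}. Write
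\[
\partial_tg_\pm\pm\hat v\cdot\nabla_xg_\pm=-\dv_vS_\pm,\qquad S_\pm=\tilde F^{\mathrm L}_\pm f_\pm+F^{\mathrm L,0}_\pm g_\pm .
\]
As above, $\|wS_\pm\|_{L^2}\le C(X+Z)$. Let $\theta_\pm=\pm i\hat v/(\sigma|k|\pm\hat v\cdot k)$. Since $1-|\hat v|\ge\frac12\jb v^{-2}$, we have $|\theta_\pm|+|\nabla_v\theta_\pm|\le C|k|^{-1}\jb v^3$. The equation for $g_\pm$ gives
\[
\widehat{\tilde J}=\sum_\pm\Big((\partial_t-i\sigma|k|)\int\theta_\pm\,\widehat{g_\pm}\,dv-\int(\widehat{S_\pm}\cdot\nabla_v)\theta_\pm\,dv\Big).
\]
We insert this in Duhamel's formula, as in \eqref{eq:duh2}, and apply the Cauchy--Schwarz inequality in $v$, noting that $\jb v^3/w\in L^2(\R^3)$. Altogether
\[
Z(t)\le CX(t)+C\int_0^t(X+Z)\,ds .
\]
Thus $X^2+Z^2\le C\int_0^t(X^2+Z^2)\,ds$, and $X=Z=0$. The last assertion follows by applying \eqref{eq:L2cons} to the difference of two solutions of \eqref{eq:spin}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:2}]
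Let $(f^0_\pm,E^0,B^0)$ be the regular solution. We claim that there is $Q_0$, depending only on $T$ and this solution, with the following property. If $\tau\le T$, and if $\tau<T_\e^*$ and $\cQ^\e(\tau)\le Q$ along a sequence $\e\to0$ for some $Q$, then
\begin{equation}\label{eq:limsup}
\limsup_{\e\to0}\cQ^\e(\tau)\le Q_0 .
\end{equation}

It suffices to prove this along a subsequence as in Proposition \ref{prop:compact}. By Lemma \ref{lem:unique}, the limits $A$ and $G$ belong to the fields $(E^0,B^0)$. Since $G$ is obtained from these fields by Riesz transforms,
\[
\|G\|_{L^m}\le C\|(E^0,B^0)\|_{L^2\cap L^\infty},\qquad\|A\|_{L^\infty}\le C\|\nabla A\|_{H^1}\le C\|B^0\|_{H^1},
\]
with absolute constants. Split $G^\e$ and $A^\e$ into frequencies $\lambda\le L$ and $\lambda>L$. By \eqref{eq:ap2}, the high frequencies contribute at most $C(C_0,T,Q)L^{-\delta}$ to $\cQ^\e(\tau)$. For the low frequencies and fixed $L$, every term containing a derivative $\e\nabla$ is $O(\e)$. The other two terms converge, by Bernstein's inequality and the convergence in $C_tL^2$. Their limits are at most an absolute constant times $\|G\|_{L^1_tL^m_x}+\|A\|_{L^\infty_{t,x}}$. Letting $\e\to0$ and then $L\to\infty$ proves \eqref{eq:limsup}.

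Now take $Q=1+\max(C_1,Q_0)$ in \eqref{eq:Teps}. Suppose that $T_\e<T$ along a sequence $\e\to0$. Then $\cQ^\e(T_\e)=Q$, and by \eqref{eq:time} we may assume that $T_\e\to T'>0$. For $\tau<T'$, \eqref{eq:ap3} and \eqref{eq:limsup} give
\[
Q\le Q_0+C(T'-\tau)^{\delta/2},
\]
with $C$ independent of $\tau$. This is false for $\tau$ close to $T'$. Hence $T_\e=T$ for all small $\e$, and Proposition \ref{prop:compact} applies on $[0,T]$. By Lemma \ref{lem:unique} all subsequences have the same limit, so the whole family converges.
\end{proof}

\appendix

\section{Derivation of the Dirac--Wigner equation}\label{app:A}

Let $X=x+\frac{\e y}2$ and $X'=x-\frac{\e y}2$. The von Neumann equation for the kernel $R(X,X')$ is
\begin{multline*}
i\e\partial_tR=\alpha_l\big(-i\e\partial_{X_l}-A_l(X)\big)R-\big(i\e\partial_{X'_l}-A_l(X')\big)R\,\alpha_l\\
+[\beta,R]-\big(A_0(X)-A_0(X')\big)R .
\end{multline*}
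Write $R=e^{i\Theta}K$, where
\[
\Theta=y\cdot\bar A=\e^{-1}(X-X')\cdot\int_0^1A(X_s)\,ds,\qquad X_s=X'+s(X-X').
\]
Since $A_l(X)=\int_0^1\frac d{ds}\big(sA_l(X_s)\big)ds$, we have
\[
\e\partial_{X_l}\Theta-A_l(X)=(X-X')_j\int_0^1s\,(\partial_lA_j-\partial_jA_l)(X_s)\,ds=\e(y\times\bar B_1)_l .
\]
The function $\Theta$ is antisymmetric in $(X,X')$. Exchanging the two points therefore gives
\[
-\e\partial_{X'_l}\Theta-A_l(X')=-\e(y\times\bar B_2)_l .
\]
Moreover $\e\partial_t\Theta-A_0(X)+A_0(X')=-\e\,y\cdot\bar E$. The operators $-i\e\nabla_X=-i\nabla_y-\frac{i\e}2\nabla_x$ and $i\e\nabla_{X'}=-i\nabla_y+\frac{i\e}2\nabla_x$ have symbols $v'$ and $v''$. We arrive at
\[
i\e\partial_tK=\cL K+\e\big(\alpha\cdot(y\times\bar B_1)K+K\,\alpha\cdot(y\times\bar B_2)-y\cdot\bar E\,K\big).
\]
As $\alpha\cdot(y\times B)=-y\cdot(\alpha\times B)$, this is \eqref{eq:DW}.

The computation remains valid under the hypotheses of Theorem \ref{thm:3}. There $\Theta\in H^1_\loc$ in $(t,x,y)$ and $R\in L^2_\loc$. To justify the product rule, replace $A$ by a mollification in the phase only. The mollified phases converge in $H^1_\loc$, so every term converges in $L^1_\loc$. Since $A\in C_tL^2_\loc$, the kernel $K$ inherits the weak continuity in time of $R$.

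\section{Explicit calculations}\label{app:B}

We show that \eqref{eq:proj} is \eqref{eq:spin} when $W=W_++W_-$. Write $\Pi=\Pi_\pm$, $\Pi'=\Pi_\mp$ and $\partial_l=\partial_{v_l}$. The matrix $\partial_l\Pi$ is off-diagonal, that is, $\Pi(\partial_l\Pi)\Pi=\Pi'(\partial_l\Pi)\Pi'=0$. Differentiating the definition of $\Pi$ gives the splitting of $\alpha_j$ into diagonal and off-diagonal parts:
\[
\alpha_j=\hat v_j(\Pi_+-\Pi_-)\pm2\jb v\,\partial_j\Pi .
\]
Differentiating $W_\pm=\Pi W_\pm\Pi$ and $W_\mp=\Pi'W_\mp\Pi'$ gives
\begin{gather*}
\Pi(\partial_lW)\Pi=\partial_lW_\pm-\big[[\partial_l\Pi,\Pi],W_\pm\big],\\
\Pi'(\partial_lW)\Pi=(\partial_l\Pi)W_\pm-W_\mp\partial_l\Pi,\qquad
\Pi(\partial_lW)\Pi'=W_\pm\partial_l\Pi-(\partial_l\Pi)W_\mp .
\end{gather*}
The derivatives $\partial_tW$ and $\nabla_xW$ are block diagonal. Hence the terms of $\Pi(\mathcal DW)\Pi$ that do not involve the off-diagonal part of $\alpha$ add up to
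\[
\partial_tW_\pm\pm\hat v\cdot\nabla_xW_\pm+F^{\mathrm L}_\pm\cdot\nabla_vW_\pm-\big[[F^{\mathrm L}_\pm\cdot\nabla_v\Pi,\Pi],W_\pm\big].
\]
The off-diagonal part of $\alpha$ contributes only through $(\alpha\times B)_l=\epsilon_{ljn}\alpha_jB_n$. It gives
\[
\pm\jb v\,\epsilon_{ljn}B_n\Big(\partial_j\Pi\,\partial_l\Pi\,W_\pm+W_\pm\,\partial_l\Pi\,\partial_j\Pi-\partial_j\Pi\,W_\mp\,\partial_l\Pi-\partial_l\Pi\,W_\mp\,\partial_j\Pi\Big).
\]
The part containing $W_\mp$ is symmetric in $(j,l)$ and drops out. What remains equals
\[
\mp\jb v\big[B\cdot(\nabla_v\Pi\times\nabla_v\Pi),W_\pm\big].
\]
Adding the two contributions gives \eqref{eq:spin}. All products make sense as distributions, because $\Pi$ is smooth and the fields do not depend on $v$.

\section{Wigner matrices}\label{app:C}

For $z=(x,\xi)$ let $\varphi_z(X)=(\pi\e)^{-3/4}e^{-|X-x|^2/2\e}e^{i\xi\cdot X/\e}$ be the coherent state. The Husimi matrix of $R$ is $\widetilde W[R](z)=(2\pi\e)^{-3}\langle\varphi_z|R|\varphi_z\rangle$, a $4\times4$ matrix. It is the convolution of the ordinary Wigner transform with the Gaussian $(\pi\e)^{-3}e^{-|z|^2/\e}$; see \cite{LP}.

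\begin{lemma}\label{lem:husimi}
Suppose that $-\Gamma^\e\le R^\e\le\Gamma^\e\le C_0\e^3$ and $\Tr(D^N\Gamma^\e D^N)\le C$ on $[0,\tau]$. Then every weak$^*$ limit $U$ in $L^\infty_tL^2$ of the ordinary Wigner transforms satisfies $U\in L^\infty$ and $\jb\xi^{2N}U\in L^\infty_tL^1$. If $R^\e\ge0$, then $U\ge0$.
\end{lemma}

\begin{proof}
The Husimi matrices have the same weak limit, and
\[
-\widetilde W[\Gamma^\e]\le\widetilde W[R^\e]\le\widetilde W[\Gamma^\e]\le(2\pi)^{-3}C_0 .
\]
The $\xi$-marginal of $\tr\widetilde W[\Gamma^\e]$ is the momentum distribution of $\Gamma^\e$, convolved with a Gaussian of variance $\e/2$. Thus $\iint\jb\xi^{2N}\tr\widetilde W[\Gamma^\e]\,dz\le C$. The resulting bounds on $\widetilde W[R^\e]$, as well as positivity, are preserved under weak limits.
\end{proof}

We conclude with the construction of initial data. Let $W_\ini$ be bounded and Hermitian with $\jb v^{2N}W_\ini\in L^1$, and let $(A_\ini,\dot A_\ini)\in H^2\times H^1$ be real and divergence free. Put $U(x,\xi)=W_\ini(x,\xi-A_\ini(x))$ and $|U|=(U^2)^{1/2}$. Choose a real even $\chi\in C_c^\infty(\R^3)$ with $\chi(0)=1$, and set
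\begin{gather*}
R^\e_\ini=\int|\varphi_z\rangle\langle\varphi_z|\otimes U(z)\,dz,\qquad
\Gamma^\e_\ini=\int|\varphi_z\rangle\langle\varphi_z|\otimes|U(z)|\,dz,\\
(A^\e_\ini,\dot A^\e_\ini)=\chi(-i\e\nabla)(A_\ini,\dot A_\ini).
\end{gather*}
Since $\int|\varphi_z\rangle\langle\varphi_z|\,dz=(2\pi\e)^3$ and $\|D^N\varphi_z\|\le C\jb\xi^N$, (H1) holds. Condition (H2) and the tightness are immediate. The ordinary Wigner transform of $R^\e_\ini$ is the convolution of $U$ with the Gaussian above, so it converges to $U$ strongly in $L^2$. The phases in \eqref{eq:K} converge locally in measure. Hence $W^\e(0)\to W_\ini$ strongly in $L^2$, and (H3) holds.

\begin{thebibliography}{99}
\bibitem{BP} I. Ben Porat. From the Maxwell--Schr\"odinger equation to the Euler--Maxwell equation in the semiclassical limit. arXiv:2610.11199, 2026.
\bibitem{BGP} F. Bouchut, F. Golse, C. Pallard. Nonresonant smoothing for coupled wave + transport equations and the Vlasov--Maxwell system. \emph{Rev. Mat. Iberoamericana} 20:865--892, 2004.
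\bibitem{DL} R. J. DiPerna, P.-L. Lions. Ordinary differential equations, transport theory and Sobolev spaces. \emph{Invent. Math.} 98:511--547, 1989.
\bibitem{GMMP} P. G\'erard, P. A. Markowich, N. J. Mauser, F. Poupaud. Homogenization limits and Wigner transforms. \emph{Comm. Pure Appl. Math.} 50:323--379, 1997.
\bibitem{GV} J. Ginibre, G. Velo. Generalized Strichartz inequalities for the wave equation. \emph{J. Funct. Anal.} 133:50--68, 1995.
\bibitem{GS} R. Glassey, W. Strauss. Singularity formation in a collisionless plasma could occur only at high velocities. \emph{Arch. Rational Mech. Anal.} 92:59--90, 1986.
\bibitem{GLMMS} F. Golse, N. Leopold, N. J. Mauser, J. M\"oller, C. Saffirio. The semi-classical limit from the Dirac equation with time-dependent external electromagnetic field to relativistic Vlasov equations. \emph{J. Math. Pures Appl.}, 2026. arXiv:2512.17849.
\bibitem{GM1} F. Golse, J. M\"oller. The Dirac equation in the classical limit: a duality approach to a convergence rate. arXiv:2610.34086, 2026.
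\bibitem{GM2} F. Golse, J. M\"oller. Velocity averaging for the Wigner equation with electromagnetic fields. arXiv:2609.21885, 2026.
\bibitem{KS} S. Klainerman, G. Staffilani. A new approach to study the Vlasov--Maxwell system. \emph{Commun. Pure Appl. Anal.} 1:103--125, 2002.
\bibitem{Laf} L. Lafleche. Propagation of moments and semiclassical limit from Hartree to Vlasov equation. \emph{J. Stat. Phys.} 177:20--60, 2019.
\bibitem{LS} N. Leopold, C. Saffirio. Derivation of the Vlasov--Maxwell system from the Maxwell--Schr\"odinger equations with extended charges. arXiv:2308.16074.
\bibitem{LP} P.-L. Lions, T. Paul. Sur les mesures de Wigner. \emph{Rev. Mat. Iberoamericana} 9:553--618, 1993.
\bibitem{LPe} P.-L. Lions, B. Perthame. Propagation of moments and regularity for the 3-dimensional Vlasov--Poisson system. \emph{Invent. Math.} 105:415--430, 1991.
\bibitem{LuS} J. Luk, R. M. Strain. Strichartz estimates and moment bounds for the relativistic Vlasov--Maxwell system. \emph{Arch. Ration. Mech. Anal.} 219:445--552, 2016.
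\bibitem{MM} P. A. Markowich, N. J. Mauser. The classical limit of a self-consistent quantum-Vlasov equation in 3D. \emph{Math. Models Methods Appl. Sci.} 3:109--124, 1993.
\bibitem{MS} N. J. Mauser, S. Selberg. Convergence of the Dirac--Maxwell system to the Vlasov--Poisson system. \emph{Comm. Partial Differential Equations} 32:503--524, 2007.
\bibitem{OAI} OpenAI. Global classical solutions of the three-dimensional relativistic Vlasov--Maxwell system. Preprint, github.com/openai/math, September 2026.
\bibitem{Rumin} M. Rumin. Balanced distribution-energy inequalities and related entropy bounds. \emph{Duke Math. J.} 160:567--597, 2011.
\bibitem{Salvi} T. Salvi. Semi-classical limit of the massive Klein--Gordon--Maxwell system toward the relativistic Euler--Maxwell system via an adapted modulated energy method. arXiv:2502.06622, 2025.
\bibitem{Shatah} J. Shatah. Normal forms and quadratic nonlinear Klein--Gordon equations. \emph{Comm. Pure Appl. Math.} 38:685--696, 1985.
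\bibitem{SM} C. Sparber, P. A. Markowich. Semiclassical asymptotics for the Maxwell--Dirac system. \emph{J. Math. Phys.} 44:4555--4572, 2003.
\bibitem{Spohn} H. Spohn. Semiclassical limit of the Dirac equation and spin precession. \emph{Ann. Physics} 282:420--431, 2000.
\bibitem{Strat} R. L. Stratonovich. A gauge invariant analog of the Wigner distribution. \emph{Sov. Phys. Dokl.} 1:414--418, 1956.
\bibitem{VGE} D. Vasak, M. Gyulassy, H.-T. Elze. Quantum transport theory for abelian plasmas. \emph{Ann. Physics} 173:462--492, 1987.
\end{thebibliography}

\end{document}
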